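\documentclass[a4paper,12pt]{article}
\usepackage[T1]{fontenc}
\usepackage{amsmath,amssymb,amsthm}

\theoremstyle{plain}
\newtheorem{thm}{Theorem}[section]
\newtheorem{cor}[thm]{Corollary}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{defn}[thm]{Definition}
\newtheorem{mainthm}{Theorem}
\renewcommand{\themainthm}{\Alph{mainthm}}

\newcommand{\N}{\mathbb{N}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\F}{\mathcal{F}}
\newcommand{\A}{\mathcal{A}}
\DeclareMathOperator{\smod}{smod}

\title{Linear Forms and Monomials\\ in the Same Monochromatic Variables}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\section*{Introduction}

Every finite coloring of $\N=\{1,2,\dots\}$ has long monochromatic arithmetic progressions and long monochromatic geometric progressions. Ultrafilters show that one color contains both, but they give no relation between the two. A progression of either kind is determined by its first two terms, so it is natural to ask whether the same two terms can serve for both. We prove that they can.

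\begin{mainthm}\label{A}
For every finite coloring of $\N$ and every $\ell\in\N$ there are $x<y$ such that
\[
x+j(y-x),\qquad x\,(y/x)^{j}\qquad(-\ell\le j\le \ell)
\]
and the common difference $y-x$ are natural numbers of the same color.
\end{mainthm}

The same holds in any number of variables. By a \emph{monomial of degree one} we mean $x_1^{e_1}\cdots x_n^{e_n}$, where the $e_i$ are integers, possibly negative, with sum $1$.

\begin{mainthm}\label{B}
Take finitely many monomials of degree one and finitely many rational linear forms in $x_1,\dots,x_n$. Suppose that
\begin{enumerate}
\item the coefficients of each form have sum $1$, or
\item the first nonzero coefficient of each form is $1$.
\end{enumerate}
Then for every finite coloring of $\N$ there are distinct $x_1,\dots,x_n$ such that the $x_i$, the values of the forms and the values of the monomials are natural numbers of the same color.
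\end{mainthm}

Case (1) is Gallai's Theorem for addition and for multiplication with a common set of variables. Case (2) adds arbitrary monomials of degree one to Folkman's Theorem. Over the positive reals we obtain distinct $x_1,\dots,x_n$ such that the arithmetic and geometric means of all their nonempty subsets have one color (Corollary~\ref{means}).

Our starting point is the thesis of Luperi Baglini \cite{LB}. It proves the partition regularity of a large class of polynomials of partial degree one, and in Section 3.7.1 it raises the problem of characterizing partition regularity when the partial degree is larger. We obtain a criterion of Rado's type for a class of equations of arbitrary partial degree, starting from three variables.

\begin{mainthm}\label{C}
Let $L_i=\sum_{j=1}^n a_{ij}x_j$, for $1\le i\le l$ with $l\ge2$, be linearly independent rational forms such that $\sum_{j\in J}a_{ij}\ne0$ for every $i$ and every nonempty $J\subseteq\{1,\dots,n\}$. Let $\lambda\in\Q^\times$, and let $e_1,\dots,e_l$ be nonzero integers with sum $1$. For the equation
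\[
z\prod_{e_i<0}L_i^{-e_i}=\lambda\prod_{e_i>0}L_i^{e_i}
\]
the following conditions are equivalent:
\begin{enumerate}
\item it is partition regular on $\N$;
\item it is injectively partition regular on $\N$;
\item $\lambda\prod_{i=1}^l\big(\sum_{j\in J}a_{ij}\big)^{e_i}=1$ for some nonempty $J\subseteq\{1,\dots,n\}$.
\end{enumerate}
\end{mainthm}

For example, $z(x+2y)^{d-1}=(x+3y)^d$ is injectively partition regular for every $d\ge2$. Theorem~\ref{conics} gives a similar criterion for a three-parameter family of conics.

The closest earlier results that we know are of three kinds. Bergelson \cite{Be} found monochromatic configurations $\{b(a+id)^j\mid 0\le i,j\le\ell\}$, and Beiglb\"ock \cite{Bei} derived them from a variant of the Hales--Jewett Theorem. There the arithmetic progression ($j=1$) meets each geometric progression ($i$ fixed) in a single term.

The second kind concerns Hindman's conjecture on finite sums and products: see Moreira \cite{Mo}, Bowen and Sabok \cite{BS}, Alweiss \cite{Al}, and the proof over $\N$ announced in \cite{OA}. Sums and quotients are treated in \cite{DLMRV}. In those patterns the variables have very different sizes. In Theorem~\ref{A} the coloring can force $y/x$ to be arbitrarily close to $1$.

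The third kind concerns homogeneous equations in few variables. Frantzikinakis and Host \cite{FH}, and Frantzikinakis, Klurman and Moreira \cite{FKM}, make two of the three variables of certain quadratic equations monochromatic. Frantzikinakis \cite{Fr} proves multiple recurrence along products of linear forms for finitely generated multiplicative actions. Our patterns are more special, but the colorings are arbitrary, every variable is colored, and there is no bound on the degree or the number of terms.

All our results come from one principle, Theorem~\ref{adjoin}. If a family of functions on a group is recurrent and is stable under translations, then any homomorphism can be added to it. The proof is elementary. It is the color focusing argument of van der Waerden (see \cite{GRS}), run in the multiplicative group, with the additive theorem of Rado used at every step. The device of confining earlier parameters to finite sets, so that they can serve as coefficients at later steps, is also used in the work on sums and products \cite{Al,BS,Mo}. We do not characterize all partition regular polynomials, and we do not prove density versions of our theorems.

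The paper has five sections. Section One contains the definitions and the linear Ramsey theory that we need. In Section Two we prove the general theorem. Section Three applies it to configurations and Section Four to polynomials. Section Five describes what remains open.

\section{Recurrent Families and Linear Ramsey Theory}

In this section we define recurrent and stable families, and we show that suitable linear forms have both properties.

\subsection{Basic definitions}

An equation is \emph{partition regular} on $\N$ if every finite coloring of $\N$ admits a monochromatic solution. It is \emph{injectively partition regular} if the solution can be taken with distinct entries.

\medskip\noindent
\textbf{Convention:} $K$ is a subfield of $\C$, $A$ is a nonzero associative $K$-algebra with identity, of finite dimension $n$, and $G$ is the group of units of $A$. Thus $G$ is the set where the polynomial
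\[
\Delta(g)=\det(a\mapsto ga)
\]
does not vanish. The main example is $A=K^n$ with the coordinatewise product.

\begin{defn}
A finite family $\F$ of functions $G\to K$ is \textbf{recurrent} if, for every nonzero polynomial $Z$ on $A$ and every finite coloring $c$ of $K^\times$, there is $(k,g)\in K^\times\times G$ with $Z(g)\ne0$ such that
\[
F(g)\ne0\quad\text{and}\quad c(kF(g))=c(k)\qquad\text{for all }F\in\F.
\]
An infinite family is recurrent if all its finite subfamilies are.
\end{defn}

The polynomial $Z$ serves to exclude trivial solutions.

\begin{lem}\label{compact}
Let $\F$ be finite and recurrent, let $Z$ be a nonzero polynomial on $A$, and let $r\in\N$. There is a finite set $E\subseteq K^\times\times G$ such that, for every $r$-coloring of $K^\times$, the pair $(k,g)$ can be found in $E$.
\end{lem}

\begin{proof}
The colorings for which a given pair works form an open subset of the compact space $\{1,\dots,r\}^{K^\times}$. These sets cover the space, so finitely many of them do.
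\end{proof}

\begin{defn}
A family $\A$ of functions $G\to K$ is \textbf{stable} if there is a map $F\mapsto F^\circ$ from $\A$ to $\A$, with $(F^\circ)^\circ=F^\circ$, such that for every $F\in\A$ and every $h\in G$ with $F^\circ(h)\ne0$ the function
\[
F_h(g)=\frac{F(hg)}{F^\circ(h)}
\]
belongs to $\A$.
\end{defn}

\subsection{Monic linear forms}

A linear form in $u_1,\dots,u_s$ is \emph{monic} if it is nonzero and its first nonzero coefficient is $1$. We use the following theorem, which is proved in \cite{Ra33} for $K=\Q$ and in \cite{Ra43} in general.

\begin{thm}[Rado]
Let $M$ be a finite matrix over $K$. Suppose that its columns can be divided into classes $I_1,\dots,I_s$ so that the sum of the columns in each $I_j$ lies in the $K$-span of the columns in $I_1\cup\dots\cup I_{j-1}$ (for $j=1$, the sum is zero). Then for every finite coloring of $K^\times$ the system $Mx=0$ has a monochromatic solution.
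\end{thm}

\begin{lem}\label{rado}
Let $\mathcal L$ be a finite set of monic forms on $K^s$, and let $W$ be a nonzero homogeneous polynomial on $K^s$. For every finite coloring of $K^\times$ there is $u\in K^s$ such that $W(u)\neq0$ and the numbers $L(u)$, $L\in\mathcal L$, are nonzero and have the same color.
\end{lem}

\begin{proof}
First we disregard $W$. Consider the system $y_L-L(u)=0$, $L\in\mathcal L$. Let $I_j$ consist of the column of $u_j$ and the columns of those $y_L$ for which $u_j$ is the first variable occurring in $L$. As the forms are monic, the sum of these columns is supported on the rows whose first variable precedes $u_j$. It is therefore a combination of columns $y_L$ from earlier classes, and Rado's Theorem applies.

Now let $\Lambda\subseteq K$ be a finite set with more than $\deg W$ elements. Apply the previous paragraph to the form $u_s$ and to all the forms
\[
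u\longmapsto L(u+u_s\mu),\qquad L\in\mathcal L,\quad \mu\in\Lambda^{s-1}\times\{0\}.
\]
These forms are monic. Indeed, the substitution changes only the coefficient of $u_s$, and it changes nothing if $L=u_s$. We obtain a point $u$ with $u_s\ne0$.

Since $W$ is homogeneous, $W(u+u_s\mu)$ is a nonzero polynomial in $\mu_1,\dots,\mu_{s-1}$. Its degree is less than $|\Lambda|$, so it is nonzero at some $\mu\in\Lambda^{s-1}\times\{0\}$. The point $u+u_s\mu$ has the required properties.
\end{proof}

\begin{defn}
Let $A=A_1\times\dots\times A_m$ be a decomposition of $A$ into nonzero algebras, where $m=1$ is allowed. An \textbf{adapted basis} $b_1,\dots,b_n$ of $A$ lists a basis of $A_1$, then a basis of $A_2$, and so on, where the basis of each $A_i$ begins with its identity element. A linear form $L$ on $A$ is \textbf{monic} for this basis if $L(u_1b_1+\dots+u_nb_n)$ is monic in $u_1,\dots,u_n$.
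\end{defn}

For $A=K^n$ there are two basic cases. If $m=1$, then $b_1=(1,\dots,1)$, and every form whose coefficients have sum $1$ is monic. If $m=n$, then the standard basis is adapted.

\begin{prop}\label{linear}
Fix an adapted basis of $A$ and $D\in\N$. The family
\[
\A_D=\{L^D\mid L\text{ is a monic linear form on }A\}
\]
is stable and recurrent.
\end{prop}

\begin{proof}
\emph{Stability.} A monic form $L$ is determined by $L^D$. Let $A_i$ be the first factor on which $L$ is not identically zero, let $1_i\in A$ be the identity of this factor, and put $L^\circ(a)=L(a1_i)$. Then $L^\circ$ is monic and $(L^\circ)^\circ=L^\circ$.

Suppose that $h\in G$ and $L^\circ(h)\ne0$. The linear form $g\mapsto L(hg)/L^\circ(h)$ vanishes on the ideals $A_1,\dots,A_{i-1}$ and takes the value $1$ at $1_i$. Hence it is monic. So $\A_D$ is stable, with $(L^D)^\circ=(L^\circ)^D$.

\emph{Recurrence.} Let $\mathcal L$ be a finite set of monic forms on $A$, let $Z$ be a nonzero polynomial, and let $c$ be a finite coloring of $K^\times$. For $u\in K^{n+1}$ put
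\[
a(u)=u_1b_1+\dots+u_nb_n,\qquad \kappa(u)=u_1+u_{n+1}.
\]
The map $u\mapsto(a(u),\kappa(u))$ is a linear isomorphism onto $A\times K$. If $d=\deg(Z\Delta)$, then
\[
W(u)=\kappa(u)^{d}\,(Z\Delta)\big(a(u)/\kappa(u)\big)
\]
is a nonzero homogeneous polynomial. Apply Lemma~\ref{rado} to $W$, to the monic forms $\kappa$ and $L\circ a$ ($L\in\mathcal L$), and to the coloring $x\mapsto c(x^D)$. For the resulting $u$, put
\[
k=\kappa(u)^D,\qquad g=a(u)/\kappa(u).
\]
Then $g\in G$ and $Z(g)\ne0$. Each number $kL(g)^D=L(a(u))^D$ is nonzero and has the color of $k$.
\end{proof}

\section{Adding Homomorphisms to a Recurrent Family}

In this section we prove the general theorem. The idea is to choose $g_1,\dots,g_r\in G$ so that every product of consecutive $g_i$ is good for the given family at a suitable base point. The base points are arranged so that the homomorphism carries one of them to another. Two base points have the same color, and this produces the additional term.

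\begin{thm}\label{adjoin}
Let $\A$ be a stable and recurrent family, and let $\varphi:G\to K^\times$ be a group homomorphism. Then $\A\cup\{\varphi\}$ is stable and recurrent.
\end{thm}

\begin{proof}
We may assume that $\varphi\notin\A$. For stability put $\varphi^\circ=\varphi$; then $\varphi_h=\varphi$ for every $h$.

For recurrence, fix a finite family $\F\subseteq\A$, a nonzero polynomial $Z$ and a number of colors $r$. After enlarging $\F$, we may assume that $F^\circ\in\F$ whenever $F\in\F$.

\medskip
\emph{Step 1: the finite sets.} We construct finite sets $E_1,\dots,E_r\subseteq K^\times\times G$ in this order, without reference to a coloring. Suppose that $E_1,\dots,E_{i-1}$ have been constructed. Letting $(k_j,g_j)$ range over $E_j$ for all $j<i$, put
\begin{align*}
H_i&=\{g_{s+1}\cdots g_{i-1}\mid 0\le s\le i-2\},\\
B_i'&=\{k_1\cdots k_{i-1}\,\varphi(g_1\cdots g_s)\mid 0\le s\le i-1\}.
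\end{align*}
Thus $H_1=\emptyset$ and $B_1'=\{1\}$. Put also
\begin{align*}
B_i&=B_i'\cup\{bF(h)\mid b\in B_i',\ F\in\F,\ h\in H_i,\ F(h)\ne0\},\\
\F_i&=\F\cup\{F_h\mid F\in\F,\ h\in H_i,\ F^\circ(h)\ne0\},\\
Z_i(g)&=Z(g)\prod_{h\in H_i}Z(hg).
\end{align*}
The set $B_i$ is a finite subset of $K^\times$. By stability, $\F_i$ is a finite subfamily of $\A$. The polynomial $Z_i$ is nonzero, since multiplication by $h\in G$ is a linear bijection of $A$. Let $E_i$ be given by Lemma~\ref{compact} for $\F_i$, $Z_i$ and $r^{|B_i|}$ colors.

\medskip
\emph{Step 2: the choices.} Let $c$ be an $r$-coloring of $K^\times$. We choose $(k_i,g_i)\in E_i$ in the opposite order, $i=r,r-1,\dots,1$. Suppose that $k_{i+1},\dots,k_r$ have been chosen, and color $u\in K^\times$ by the tuple
\[
\big(c(u\,k_{i+1}\cdots k_r\,b)\big)_{b\in B_i}.
\]
This uses at most $r^{|B_i|}$ colors. Hence there is $(k_i,g_i)\in E_i$ with $Z_i(g_i)\ne0$ such that, for all $F\in\F_i$ and $b\in B_i$,
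\begin{equation}\label{focus}
F(g_i)\ne0\quad\text{and}\quad
c\big(k_i\cdots k_r\,b\,F(g_i)\big)=c\big(k_i\cdots k_r\,b\big).
\end{equation}
When all the choices have been made, put
\[
z_s=k_1\cdots k_r\,\varphi(g_1\cdots g_s)\qquad(0\le s\le r).
\]

\noindent\textbf{Claim:} If $0\le s<i\le r$ and $F\in\F$, then $F(g_{s+1}\cdots g_i)\neq0$ and
\[
c\big(z_sF(g_{s+1}\cdots g_i)\big)=c(z_s).
\]

We fix $s$ and use induction on $i$, for all $F\in\F$ at once. Write
\[
z_s=k_i\cdots k_r\,b,\qquad\text{where } b=k_1\cdots k_{i-1}\varphi(g_1\cdots g_s)\in B_i'.
\]
If $i=s+1$, the claim is an instance of \eqref{focus}.

Suppose that $i>s+1$, and let $h=g_{s+1}\cdots g_{i-1}\in H_i$. By the inductive hypothesis for $F^\circ$, the number $z_sF^\circ(h)$ is nonzero and has the color of $z_s$. In particular $F_h\in\F_i$ and $bF^\circ(h)\in B_i$. Now
\[
z_sF(hg_i)=k_i\cdots k_r\,\big(bF^\circ(h)\big)\,F_h(g_i).
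\]
By \eqref{focus}, this number is nonzero and has the color of $z_sF^\circ(h)$, which is the color of $z_s$. The claim follows.

\medskip
\emph{Step 3: conclusion.} Two of the $r+1$ numbers $z_0,\dots,z_r$ have the same color, say $z_s$ and $z_i$ with $s<i$. Put $k=z_s$ and $g=g_{s+1}\cdots g_i$. By the claim, $kF(g)$ is nonzero and has the color of $k$ for every $F\in\F$. The same is true of $k\varphi(g)=z_i$. Finally $Z(g)\ne0$, because $Z(g)$ is one of the factors of $Z_i(g_i)$.
\end{proof}

\begin{thm}[Main Theorem]\label{main}
Let $L_1,\dots,L_p$ be linear forms on $A$ that are monic for one adapted basis. Let $\varphi_1,\dots,\varphi_q:G\to K^\times$ be homomorphisms, let $D\in\N$, and let $Z$ be a nonzero polynomial on $A$.
\begin{enumerate}
\item For every finite coloring of $K^\times$ there are $k\in K^\times$ and $g\in G$, with $Z(g)\neq0$, such that
\begin{equation}\label{pattern}
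k,\quad kL_1(g)^D,\ \dots,\ kL_p(g)^D,\quad k\varphi_1(g),\ \dots,\ k\varphi_q(g)
\end{equation}
are nonzero and have the same color.
\item If $K=\Q$, then for every finite coloring of $\N$ there are $k\in\N$ and $g\in G$, with $Z(g)\neq0$, such that the numbers \eqref{pattern} belong to $\N$ and have the same color.
\end{enumerate}
\end{thm}

\begin{proof}
(1) Start from Proposition~\ref{linear} and apply Theorem~\ref{adjoin} $q$ times.

(2) Let $c$ be an $r$-coloring of $\N$. By (1) and Lemma~\ref{compact}, one finite set $E$ of pairs $(k,g)$ suffices for all $2r$-colorings of $\Q^\times$. Let $S$ be the set of nonzero numbers \eqref{pattern} with $(k,g)\in E$, and let $M\in\N$ be a common denominator of $S$. Color $x\in S$ by the pair $(\operatorname{sgn}x,\,c(M|x|))$, and extend this coloring arbitrarily to $\Q^\times$. Some $(k,g)\in E$ makes \eqref{pattern} monochromatic. In particular all its terms have the sign of $k$. The pair $(M|k|,g)$ then has the required properties.
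\end{proof}

\section{Partition Regularity of Configurations}

In this section we apply the Main Theorem with $A=K^n$ and $D=1$, and we write $x=kg$. If $F$ is a linear form or a monomial of degree one, then $kF(g)=F(x)$. Every monomial is a homomorphism on $G=(K^\times)^n$.

\subsection{Progressions, sums and means}

\begin{proof}[Proof of Theorem~\ref{A}]
Take $A=\Q^2$ with $m=1$ and the adapted basis $(1,1),(0,1)$. The forms $x+j(y-x)$ take the value $1$ at $(1,1)$. The form $y-x$ vanishes at $(1,1)$ and takes the value $1$ at $(0,1)$. So all these forms are monic. Apply Theorem~\ref{main}(2) to them and to the monomials $x^{1-j}y^j$, $|j|\le\ell$. Since $y-x\in\N$, we have $x<y$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{B}]
Take $A=\Q^n$. In case (1) take $m=1$ and any adapted basis. In case (2) take $m=n$ and the standard basis. In both cases the given forms and the coordinates $x_i$ are monic. Apply Theorem~\ref{main}(2) with $Z=\prod_{i<j}(x_i-x_j)$.
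\end{proof}

The homomorphisms in the Main Theorem need not be rational functions, so over the reals we may take roots.

\begin{cor}\label{means}
For every finite coloring of $\R_{>0}$ and every $n$ there are distinct $x_1,\dots,x_n>0$ such that all the numbers
\[
\frac1{|I|}\sum_{i\in I}x_i,\qquad\Big(\prod_{i\in I}x_i\Big)^{1/|I|}\qquad(\emptyset\ne I\subseteq\{1,\dots,n\})
\]
have the same color.
\end{cor}

\begin{proof}
Given $c$, color $x\in\R^\times$ by $(\operatorname{sgn}x,c(|x|))$. Apply Theorem~\ref{main}(1) with $A=\R^n$, $m=1$ and $Z=\prod_{i<j}(g_i-g_j)$. Use the forms $|I|^{-1}\sum_{i\in I}g_i$ and the homomorphisms $\prod_{i\in I}|g_i|^{1/|I|}$. Since $k$ and $kg_i$ have the same sign, every $g_i$ is positive. Take $x_i=|k|g_i$.
\end{proof}

\subsection{A characterization in two variables}

For the necessary conditions we use Rado's colorings. If $p$ is a prime and $x\in\Q^\times$, let $v_p(x)$ be the $p$-adic valuation of $x$, and let $\smod_p(x)\in\mathbb F_p^\times$ be the residue of $xp^{-v_p(x)}$. The map $\smod_p$ is a homomorphism. We call $p$ \emph{large} if it divides no numerator or denominator of the finitely many nonzero rational constants under consideration, including their nonzero differences.

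\begin{lem}\label{digit}
Let $x_1,\dots,x_n\in\N$ satisfy $\smod_p(x_j)=\sigma$ for all $j$. Let $w\in\{0,1\}^n$ be the indicator vector of the indices at which $v_p(x_j)$ is minimal. If the linear form $L$ has $p$-integral coefficients and $L(w)$ is a $p$-adic unit, then $L(x)\neq0$ and $\smod_p(L(x))\equiv L(w)\sigma\pmod p$.
\end{lem}

\begin{proof}
If $v$ is the minimal valuation, then $p^{-v}x\equiv\sigma w\pmod p$.
\end{proof}

A list of functions of $x,y$ is \emph{partition regular} if for every finite coloring of $\N$ there are $x\neq y$ at which all its members take natural values of one color.

\begin{thm}\label{two}
Let $L_1,\dots,L_s$ be nonzero rational linear forms in $x,y$, let $\lambda_1,\dots,\lambda_q\in\Q^\times$, and let $e_1,\dots,e_q\in\Z$. The following conditions are equivalent:
\begin{enumerate}
\item the list $x,\ y,\ L_i(x,y)\ (i\le s),\ \lambda_jx^{1-e_j}y^{e_j}\ (j\le q)$ is partition regular;
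\item the list $x,\ y,\ L_i(x,y)\ (i\le s)$ is partition regular, and every $\lambda_j$ is $1$.
\end{enumerate}
\end{thm}

\begin{proof}
$(1)\Rightarrow(2)$ The linear list is part of the full list. A configuration that is monochromatic for $\smod_p$ gives $\smod_p(\lambda_j)=1$. For large $p$ this forces $\lambda_j=1$.

$(2)\Rightarrow(1)$ Take a large prime $p$ and $x\ne y$ for which the linear list is monochromatic for $\smod_p$. Write $L_i=\alpha_ix+\beta_iy$.

Suppose that $v_p(x)<v_p(y)$. If $\alpha_i\ne0$, then Lemma~\ref{digit} gives $\alpha_i=1$. If $\alpha_i=0$, then $\beta_i=1$. So all the forms are monic for the adapted basis $(1,0),(0,1)$, with $m=2$. The case $v_p(y)<v_p(x)$ is symmetric.

Suppose that $v_p(x)=v_p(y)$. By Lemma~\ref{digit}, each sum $\alpha_i+\beta_i$ is $0$ or $1$. The forms with sum $0$ are $\beta_i(y-x)$. They have the same color, so their coefficients $\beta_i$ have a common value $\beta$; put $\beta=1$ if there are no such forms. Then all the forms are monic for the adapted basis $(1,1),(0,1/\beta)$, with $m=1$.

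In each case Theorem~\ref{main}(2) applies, with $Z=x-y$.
\end{proof}

\section{Partition Regularity of Polynomials}

In this section the product on $\Q^n$ is chosen to fit the equation. Its identity element will be the $0$--$1$ vector that appears in Rado's condition. We use the following observation.

\medskip\noindent
\textbf{Fact:} Suppose that $\Q^n$ has an algebra structure whose identity is a nonzero vector $w\in\{0,1\}^n$. Then the coordinates $x_1,\dots,x_n$ are monic for some adapted basis with $m=1$.

\medskip
Indeed, complete $w$ to a basis by adding standard basis vectors. Each coordinate takes only the values $0$ and $1$ on this basis.

\subsection{Products of linear forms}

\begin{proof}[Proof of Theorem~\ref{C}]
Put $R=\lambda\prod_iL_i^{e_i}$. Condition (3) says that $R(w)=1$ for some nonzero $w\in\{0,1\}^n$. The implication $(2)\Rightarrow(1)$ is trivial.

$(1)\Rightarrow(3)$ Let $p$ be large with respect to $\lambda$, the $a_{ij}$, and all the numbers $L_i(w)$ and $R(w)-1$ with $w\in\{0,1\}^n\setminus\{0\}$. Take a solution on which $\smod_p$ has the constant value $\sigma$, and let $w$ be as in Lemma~\ref{digit}. By hypothesis $L_i(w)\ne0$. Hence $L_i(x)\ne0$ and $\smod_p(L_i(x))\equiv L_i(w)\sigma$ for every $i$. So $z=R(x)$, and since $\sum e_i=1$ we get $\sigma\equiv R(w)\sigma\pmod p$. By the choice of $p$, this gives $R(w)=1$.

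$(3)\Rightarrow(2)$ Let $R(w)=1$. Complete $L_1,\dots,L_l$ to a basis $L_1,\dots,L_n$ of the dual of $\Q^n$. By adding multiples of $L_1$ to the new forms, we can arrange that $L_i(w)\ne0$ for all $i\le n$. Use the linear isomorphism
\[
x\longmapsto\Big(\frac{L_1(x)}{L_1(w)},\dots,\frac{L_n(x)}{L_n(w)}\Big)
\]
to pull back the coordinatewise product of $\Q^n$. The resulting algebra has identity $w$, and
\[
R=\prod_{i=1}^l\big(L_i/L_i(w)\big)^{e_i}
\]
is a homomorphism on its group of units.

Since $l\ge2$ and $\sum e_i=1$, some $e_i$ is negative. So $R$ is not a polynomial, and $x_1,\dots,x_n,R$ are distinct rational functions. Let $Z$ be the product of the numerators of their pairwise differences. By the Fact, Theorem~\ref{main}(2) applies with $D=1$ to the coordinates and to $R$. It gives distinct monochromatic natural numbers $x_j=kg_j$ and $z=kR(g)=R(x)$, which solve the equation.
\end{proof}

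\subsection{A family of conics}

Here we take $D=2$, and the algebra may be a quadratic number field.

\begin{thm}\label{conics}
Let $\alpha,\beta,\gamma\in\Q^\times$ with $(\alpha+\beta)^2\ne\gamma$. For the equation
\[
(z-\alpha x-\beta y)^2=\gamma xy
\]
the following conditions are equivalent:
\begin{enumerate}
\item it is partition regular on $\N$;
\item it is injectively partition regular on $\N$;
\item $\gamma$ is a rational square, and at least one of $\alpha=1$, $\beta=1$, $(1-\alpha-\beta)^2=\gamma$ holds.
\end{enumerate}
\end{thm}

\begin{proof}
The implication $(2)\Rightarrow(1)$ is trivial. When $\gamma=\delta^2$ we write
\[
Q(u,v)=\alpha u^2+\delta uv+\beta v^2.
\]

$(1)\Rightarrow(3)$ For any solution, $\gamma xy$ is a rational square. Color $x$ by the parities of $v_p(x)$ at the primes with $v_p(\gamma)\ne0$. A monochromatic solution shows that $\gamma>0$ and that all its valuations are even. So $\gamma=\delta^2$ with $\delta\in\Q$.

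Now take a large prime $p$ and a solution that is monochromatic for $\smod_p$. Since $xy$ is a square, we can write $x=ku^2$ and $y=kv^2$ with $u,v$ coprime integers. We choose the sign of $v$ so that $z=kQ(u,v)$.

If $p\mid v$, then $Q(u,v)\equiv\alpha u^2\pmod p$, and comparing $z$ with $x$ gives $\alpha=1$. Similarly, if $p\mid u$, then $\beta=1$. Otherwise, comparing $x$ with $y$ gives $v\equiv\pm u\pmod p$, and so
\[
Q(u,v)\equiv(\alpha+\beta\pm\delta)u^2\pmod p.
\]
The coefficient is nonzero by hypothesis. Comparing $z$ with $x$ shows that it equals $1$, so $(1-\alpha-\beta)^2=\gamma$.

$(3)\Rightarrow(2)$ For a suitable sign of $\delta$ we have $Q(w)=1$, where $w$ is one of $(1,0)$, $(0,1)$, $(1,1)$. Let $w'$ complete $w$ to a basis, and write
\[
Q(sw+tw')=s^2+ast+bt^2.
\]
Identify $sw+tw'$ with $s+tX$ in the algebra $A=\Q[X]/(X^2-aX+b)$. The identity of $A$ is $w$ and its norm form is $Q$. Hence $Q$ is a homomorphism from $G$ to $\Q^\times$.

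By the Fact, the coordinates $u,v$ are monic. Apply Theorem~\ref{main}(2) with $D=2$ and
\[
Z=(u^2-v^2)(Q-u^2)(Q-v^2),
\]
which is nonzero because $\delta\ne0$. We obtain distinct monochromatic natural numbers $x=ku^2$, $y=kv^2$ and $z=kQ(u,v)$. They solve the equation.
\end{proof}

For example, $(z-x-y)^2=xy$ is injectively partition regular. In this case $A=\Q(\sqrt{-3})$.

The equations in this section are homogeneous. By \cite[Proposition 3.5.11]{LB}, when one of them is injectively partition regular, its witnessing ultrafilters form a closed two-sided multiplicative ideal. So every member of every ultrafilter in the closure of the smallest ideal of $(\beta\N,\odot)$ contains an injective solution.

\section{Further Studies}

We indicate two directions in which our argument stops short.

\subsection{Density versions}

Theorem~\ref{A} without the term $y-x$, and Theorem~\ref{B}(1), have constant solutions. One may therefore expect density versions of them. The proof of Theorem~\ref{adjoin} gives no control over the color in which the configuration appears.

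\medskip\noindent
\textbf{Question 1:} Does every subset of $\N$ with positive upper multiplicative Banach density contain, for every $\ell$, nonconstant arithmetic and geometric progressions of length $\ell$ with the same first two terms?

\subsection{Diagonal quadratic equations}

Theorem~\ref{adjoin} applies to any stable family. Take $A=K=\Q$ and
\[
\A=\{t\mapsto 1+at^2\mid a\in\Q\}.
\]
This family is stable, with $F^\circ=1$ for every $F$. We do not know whether it is recurrent.

\begin{prop}
If $\A$ is recurrent, then $x^2+dy^2=z^2$ is injectively partition regular on $\N$ for every $d\in\Q_{>0}$.
\end{prop}

\begin{proof}
Add the homomorphism $\varphi(t)=t$ by Theorem~\ref{adjoin}, and pass to $\N$ as in Theorem~\ref{main}(2). With a suitable $Z$, this gives distinct monochromatic numbers
\[
x=k(1-dt^2/4),\qquad y=kt,\qquad z=k(1+dt^2/4),
\]
and $z^2-x^2=dy^2$.
\end{proof}

The hypothesis is a refinement of van der Waerden's Theorem.

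\medskip\noindent
\textbf{Question 2:} For every finite coloring of $\N$ and every $\ell$, is there a monochromatic progression $\{a+jb\mid -\ell\le j\le\ell\}$ in which $b/a$ is the square of a nonzero rational number?

\begin{thebibliography}{99}

\bibitem{Al} R. Alweiss, \emph{Monochromatic sums and products over $\Q$}, arXiv preprint, 2023.

\bibitem{Bei} M. Beiglb\"ock, \emph{A variant of the Hales--Jewett theorem}, Bull. London Math. Soc. 40 (2008), 210--216.

\bibitem{Be} V. Bergelson, \emph{Multiplicatively large sets and ergodic Ramsey theory}, Israel J. Math. 148 (2005), 23--40.

\bibitem{BS} M. Bowen and M. Sabok, \emph{Monochromatic products and sums in the rationals}, arXiv:2210.12290.

\bibitem{DLMRV} M. Di Nasso, L. Luperi Baglini, R. Mennuni, M. Ragosta and A. Vegnuti, \emph{Monochromatic sums and quotients in $\N$}, arXiv:2603.03115.

\bibitem{Fr} N. Frantzikinakis, \emph{Decomposition results for multiplicative actions and applications}, arXiv:2503.15175.

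\bibitem{FH} N. Frantzikinakis and B. Host, \emph{Higher order Fourier analysis of multiplicative functions and applications}, J. Amer. Math. Soc. 30 (2017), 67--157.

\bibitem{FKM} N. Frantzikinakis, O. Klurman and J. Moreira, \emph{Partition regularity of Pythagorean pairs}, Forum Math. Pi 13 (2025).

\bibitem{GRS} R. Graham, B. Rothschild and J. Spencer, \emph{Ramsey Theory}, second edition, Wiley, 1990.

\bibitem{LB} L. Luperi Baglini, \emph{Hyperintegers and Nonstandard Techniques in Combinatorics of Numbers}, PhD thesis, Universit\`a di Siena, 2012.

\bibitem{Mo} J. Moreira, \emph{Monochromatic sums and products in $\N$}, Ann. of Math. 185 (2017), 1069--1090.

\bibitem{OA} OpenAI, \emph{Monochromatic finite sums and products in the positive integers}, preprint, 2026, github.com/openai/math.

\bibitem{Ra33} R. Rado, \emph{Studien zur Kombinatorik}, Math. Z. 36 (1933), 424--480.

\bibitem{Ra43} R. Rado, \emph{Note on combinatorial analysis}, Proc. London Math. Soc. (2) 48 (1943), 122--160.

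\end{thebibliography}

\end{document}
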